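# Shock-Free Transonic Potential Flows in Convex Nozzles with a Sharp Throat

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct subsonic–supersonic potential flows without shocks in a symmetric plane nozzle whose throat is a corner and whose convergent part is an arbitrary convex domain. The only hypothesis is that the wall reaches the throat at an angle below an explicit constant, about $21^\circ$ for air. The contraction ratio and the wall curvature are unrestricted, and no background flow is used. For a class of curved walls, the flow and its mass flux are unique. For smaller angles, every such convergent part can be completed to a de Laval nozzle that carries a global shock-free flow with uniform supersonic outflow. The proof rests on a monotonicity theorem for the Tricomi problem, which excludes limit lines.

## 1. Introduction

A gas driven through a de Laval nozzle by a large pressure drop is subsonic in the convergent part, crosses a sonic curve near the throat, and leaves at supersonic speed. The *direct problem* of nozzle theory asks for this flow when the walls are given [3, 7, 9]. The equation changes type across an unknown curve, and the mass flux is unknown too.

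To our knowledge, the existing constructions of shock-free flows between given curved walls are local or perturbative. Kuz'min [10] perturbs a known accelerating flow. Yuan and He [20] do so on a surface that imitates a nozzle, and Weng and Xin [17, 18] do so for a quasi-two-dimensional model and for ducts with an external force. Wang and Xin [16] treat true nozzles with gently sloping walls and a flat throat, $f''=o(x^2)$, where the sonic curve is straight. See [13] for recent work on the supersonic side. For large data one has subsonic and subsonic–sonic flows [19] and subsonic jets [2]. Compensated compactness [6] aims at weak solutions, and neither locates the sonic curve nor excludes shocks.

The closest earlier work is Frankl's [8]. He reduced the discharge of a gas between two *plane* walls to a Tricomi problem in the hodograph plane. For curved walls the hodograph domain is unknown. Moreover, a hodograph solution need not be a flow, because the map to the physical plane may fold along a limit line.

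In this paper we solve the direct problem for every convex convergent part that ends in a corner of angle $\alpha<\alpha_*(\gamma)$. The flow extends from upstream infinity to a supersonic Mach line that crosses the nozzle (Theorem 4.1). We also prove uniqueness (Theorem 4.2) and a global continuation (Theorem 4.3). Remark 4.5 lists what is not proved.

Several tools are classical. The bound on $\alpha$ is the condition in the maximum principle of Agmon, Nirenberg and Protter [1]. The Legendre function $W$ below comes from the subsonic theory of Brezis and Stampacchia [5]; see also [15]. Approximation by polygons goes back to Weinstein's work on jets [4]. The main new steps are the monotonicity in Theorem 3.2, which holds even where the gas decelerates along the wall, and the comparison argument behind Theorem 4.2.

Section 2 sets up the problem in the hodograph plane. Section 3 treats the linear mixed-type problem. Section 4 states and proves the main results.

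## 2. Formulation of the problem

Let the pressure be $\rho^\gamma/\gamma$ with $\gamma>1$, and let the sonic speed and density be $1$. The potential flow equation is
$$\operatorname{div}(\rho\nabla\varphi)=0,\qquad \rho=\Big(\frac{\gamma+1-(\gamma-1)q^2}{2}\Big)^{1/(\gamma-1)},\qquad q=|\nabla\varphi|. \tag{2.1}$$
Let $M$ be the Mach number, $j=\rho q\le1$, and $\theta$ the flow angle. With $\mathbf t=(\cos\theta,\sin\theta)$ and $\mathbf n=(-\sin\theta,\cos\theta)$, we have $\nabla\varphi=q\mathbf t$, and the stream function satisfies $\nabla\psi=j\mathbf n$.

The nozzle is $\{|y|<f(x)\}$, where $f$ is continuous and $f\ge f(0)=b>0$. We assume:

**(C)** $f$ is concave and nonincreasing on $(-\infty,0]$, and $f'(0-)=-\tan\alpha<0$.

The limit $f(-\infty)$ may be infinite. We write $A=(0,b)$. All flows are symmetric, and we describe them in $y\ge0$. A *flow with flux $m$* is a weak solution of (2.1) with continuous velocity whose stream function extends continuously to the wall, with $\psi=m$ there and $\psi=0$ on the axis.

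Put $\sigma=\int_1^q\rho\,dq/q$ and $K=(1-M^2)/\rho^2$. Then
$$(1/q)_\sigma=-1/j,\quad (1/j)_\sigma=-K/q,\quad \rho_\sigma=-M^2,\quad K_\sigma=-(\gamma+1)M^4/\rho^3 .$$
As a function of $(\theta,\sigma)$, $\Psi=m-\psi$ solves Chaplygin's equation
$$\mathcal L\Psi:=K\Psi_{\theta\theta}+\Psi_{\sigma\sigma}=0. \tag{2.2}$$
With $P=\Psi_\theta$ and $Q=-\Psi_\sigma$, the position $X=(x,y)$ satisfies
$$X_\theta=\frac Qq\mathbf t-\frac Pj\mathbf n,\qquad X_\sigma=\frac{KP}q\mathbf t+\frac Qj\mathbf n. \tag{2.3}$$
The Jacobian is $(Q^2+KP^2)/(qj)$. Where it is nonzero, a solution of (2.2) defines a flow, and along streamlines $(\theta_\varphi,\sigma_\varphi)=(Q,P)/(Q^2+KP^2)$. The function $W=-(X-A)\cdot\mathbf n-\Psi/j$ satisfies
$$X=A+W_\theta\mathbf t-(W+\Psi/j)\mathbf n,\qquad W_\sigma=\frac{K\Psi}q,\qquad W_{\theta\theta}+W=\frac Qq-\frac\Psi j. \tag{2.4}$$
Conversely, if $W$ satisfies the last two identities, then the first defines a solution of (2.3).

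For $\sigma>0$ let $\mu=\arcsin(1/M)$ and
$$k=\sqrt{-K},\quad \nu=\int_0^\sigma k,\quad a=\sqrt k,\quad \lambda=\frac{k_\nu}{4k},\quad r=\theta+\nu,\quad s=\theta-\nu.$$
With $U=Q-kP$ and $V=Q+kP$, we have
$$d\varphi=\frac{U\,dr+V\,ds}2,\quad d\psi=\frac{U\,dr-V\,ds}{2k},\quad X_r=\frac U{2q}(\mathbf t+\mathbf n\tan\mu),\quad X_s=\frac V{2q}(\mathbf t-\mathbf n\tan\mu), \tag{2.5}$$
and (2.2) becomes
$$(U/a)_s=\lambda V/a,\qquad (V/a)_r=-\lambda U/a. \tag{2.6}$$

A computation gives
$$k_\nu=\frac{(\gamma+1)M^4}{2\rho(M^2-1)},\qquad \frac{a_{\nu\nu}}a=\frac{(\gamma+1)M^4}{16(M^2-1)^3}\big[(3\gamma-1)M^4+4(3-2\gamma)M^2-16\big].$$
Let $M_*>1$ be the zero of the bracket and $\nu_*=\nu(M_*)$. Then $a$ is concave on $(0,\nu_*]$. We define
$$\alpha_*=2\nu_* .$$
For $\gamma=1.4$, $M_*\approx1.454$ and $\alpha_*\approx21.1^\circ$. One checks that $M_*^2<8/3$ for all $\gamma$, and that $M_*^2<9/4$ for $\gamma\le2$. Also $\nu\le\frac2{\gamma+1}(\sqrt{M^2-1}-\arctan\sqrt{M^2-1})$. Hence
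$$\alpha_*<\pi/5<\mu\qquad\text{for }\nu\le\nu_*. \tag{2.7}$$

From now on $\alpha<\alpha_*$. We write
$$\mathcal S=(-\alpha,0)\times(-\infty,0),\qquad \Sigma=(-\alpha,0)\times\{0\},\qquad z_A=(-\alpha,0),\qquad z_O=(0,0),$$
and $\tau=\Psi|_\Sigma$, extended by zero to $\theta<-\alpha$. The sonic curve will be the image of $\Sigma$. The expansion fan at $A$ corresponds to the condition $\Psi=0$ on the characteristic $s=-\alpha$.

## 3. Solvability of linear problem

### 3.1. The supersonic region as a boundary operator

Fix $0<r_1\le\nu_*$ and $\nu_1<\nu_*$ with $r_1+\alpha\le2\nu_1$. If $\alpha\le\nu_*/2$, take $r_1=\nu_*$ and $\nu_1=3\nu_*/4$.

Let $\varpi\ge0$ be the product of $-a_{\nu\nu}/a$ and a smooth cutoff that equals $1$ on $(0,\nu_1]$ and $0$ on $[\nu_*,\infty)$. In this subsection we redefine $a$ for $\nu>\nu_1$ by $a_{\nu\nu}+\varpi a=0$, keeping $k=a^2$ and $d\sigma=d\nu/k$.

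By Sturm comparison, the new $a$ and $a_\nu/a$ are at least the old ones on $[\nu_1,\nu_*]$. Beyond $\nu_*$ the new $a$ is linear and increasing. So $\sigma$ ranges over a finite interval $(0,\bar\sigma)$, and
$$\bar\sigma\le\sigma+2/k_\nu\le\sigma+\rho<1,$$
where the right sides refer to the true gas at $M=M_*$. Put $\kappa=1/\bar\sigma>1$.

Let $\zeta(\sigma,p)$ solve $\zeta_{\sigma\sigma}=p^2k^2\zeta$ with $a\zeta=e^{-p\nu}$ for $\nu\ge\nu_*$, and put $G=-\zeta_\sigma/\zeta$.

**Lemma 3.1.** *(a) For $\sigma>0$ there is a finite measure $\omega_\sigma\ge0$ such that*
$$G(\sigma,p)=\frac1{\bar\sigma-\sigma}+kp+\int_0^\infty(1-e^{-pt})\,\omega_\sigma(dt).$$

*(b) $G(0,p)=\kappa+\int_0^\infty(1-e^{-pt})J(t)\,dt$, where $J\ge0$ is smooth on $(0,\infty)$ and $J\sim ct^{-5/3}$ at $0$, with $c>0$. Moreover $G(0,p)\sim\sum_{i\ge0}c_ip^{(2-2i)/3}$ uniformly in $\operatorname{Re}p\ge1$.*

*(c) $\zeta(\sigma,p)/\zeta(0,p)$ is the Laplace transform of a measure $h_\sigma\ge0$ on $[\nu,\infty)$ of mass at most $1$. Locally uniformly in $0<\nu\le\nu_*$, its density near $t=\nu$ is $c(\sigma)(t-\nu)^{-5/6}+O(1)$, with $c(\sigma)>0$.*

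*Proof. Step 1. Signs.* The function $\eta=a\zeta$ solves $\eta_{\nu\nu}=(p^2-\varpi)\eta$. For real $p\ge0$ it is positive, and the Riccati equation for $\omega=p+\eta_\nu/\eta$ reads
$$\omega(\nu)=\int_\nu^\infty e^{-2p(\nu'-\nu)}(\varpi+\omega^2)(\nu')\,d\nu'.$$
Iteration from $0$ gives Laplace transforms of an increasing sequence of positive measures. Their masses are bounded by the value of $\omega$ at $p=0$. So $\omega$ is the transform of a finite positive measure. Since $G=k(a_\nu/a+p-\omega)$ and $G(\sigma,0)=1/(\bar\sigma-\sigma)$, this proves (a).

Thus $G(\sigma,\cdot)$ is a Bernstein function. Pointwise limits of Bernstein functions are Bernstein functions, and $e^{-F}$ is the transform of a sub-probability measure when $F$ is one [14]. Apply this to $G(0,\cdot)$ and to $\int_0^\sigma G-p\nu$. We obtain the signs in (b) and (c).

*Step 2. Expansions.* The variable $\varsigma=(3\nu/2)^{2/3}$ is smooth in $\sigma\ge0$, with $\varsigma_\sigma>0$. The equation for $\zeta$ has a formal solution [11, Ch. 11]
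$$\varsigma_\sigma^{-1/2}\Big[\operatorname{Ai}(p^{2/3}\varsigma)\sum_{i\ge0} A_ip^{-2i}+p^{-4/3}\operatorname{Ai}'(p^{2/3}\varsigma)\sum_{i\ge0} B_ip^{-2i}\Big],$$
with smooth coefficients and $A_0=1$. For $\nu\ge\nu_*$, its product with $ae^{p\nu}$ expands in powers of $p$ with constant coefficients, because $\varpi=0$ there.

A long truncation therefore satisfies the equation on $0\le\nu\le\nu_*$, and the condition $\zeta_\sigma=-(kp+aa_\nu)\zeta$ at $\nu_*$, up to any given power of $1/|p|$. Let $e$ be its difference from the multiple of $\zeta$ with the same value at $0$. Multiply the equation for $e$ by $\bar p\bar e$, integrate, and take real parts. This bounds $\operatorname{Re}p\int(|e_\sigma|^2+|p|^2k^2|e|^2)$ by the errors, with the loss of a fixed power of $|p|$. The same identity shows that $\zeta(0,p)\neq0$.

So the formal series is asymptotic in $\operatorname{Re}p\ge1$. It gives the expansion in (b), with $c_0>0$, and
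$$\zeta(\sigma,p)/\zeta(0,p)=e^{-p\nu}p^{-1/6}\big(c'(\sigma)+O(1/p)\big),\qquad c'(\sigma)>0.$$
Inverting the Laplace transform term by term completes the proof. ∎

Let $N=G(0,\partial_\theta)$. With $\bar J(t)=\int_t^\infty J$ and one-sided convolutions,
$$N\tau=\kappa\tau+\int_0^\infty\big(\tau(\theta)-\tau(\theta-t)\big)J(t)\,dt=\kappa\tau+(\bar J*\tau)'. \tag{3.1}$$
The symbol of $N$ has real part at least $\kappa$ and size $O(1+|\xi|^{2/3})$. The function $h_\sigma*\tau$ solves (2.2) for $0<\nu\le\nu_1$, vanishes for $s<-\alpha$, and has Cauchy data $(\tau,-N\tau)$ on $\Sigma$. So the fan condition becomes $Q=N\tau$ on $\Sigma$.

We also need the solution $w=w[\tau]$ of $w''+w=N\tau-\tau$ with $w(-\alpha)=w'(-\alpha)=0$. It is
$$w[\tau]=E*\tau,\qquad E=(\kappa-1)\sin+\cos*\bar J>0\ \text{ on }(0,\alpha]. \tag{3.2}$$
Here $E(0)=0$ and $E'$ is integrable.

### 3.2. The Tricomi problem in a slit strip

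Let $0=\theta_0>\theta_1>\dots>\theta_n=-\alpha$, and let $\sigma_0,\dots,\sigma_{n-1}<0$. Define the slits $\Gamma_i=\{\theta_i\}\times(-\infty,\sigma_i]$ and put $D=\mathcal S\setminus\bigcup\Gamma_i$. Consider
$$\begin{cases}\mathcal L\Psi=0\ \text{ in }D,\qquad Q=N\tau\ \text{ on }\Sigma,\\ \Psi=0\ \text{ on }\{\theta=-\alpha\}\text{ and on each }\Gamma_i,\qquad \Psi=m\ \text{ on }\{0\}\times(\sigma_0,0).\end{cases} \tag{3.3}$$
A weak solution is bounded and has finite energy $\int(K\Psi_\theta^2+\Psi_\sigma^2)$ on bounded sets away from $(0,\sigma_0)$. Test functions are taken in $C_c^\infty(D\cup\Sigma)$. Finite energy implies $\tau\in H^{1/3}$, so the form of $N$ is bounded. The corners $z_A$ and $z_O$ have zero capacity.

**Theorem 3.2.** *Problem (3.3) has a unique weak solution. The function $\tau$ is nondecreasing, $P\ge0$ wherever $Q>0$, and*
$$0\le\Psi\le m\,\frac{\theta+\alpha}\alpha,\qquad \Psi\le Cm\,\frac{q^2}{q(\sigma_0)^2}. \tag{3.4}$$
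*Both $\Psi\in L^1_{\rm loc}$ and $\tau\in L^1$ depend continuously on $(\sigma_i)$.*

*Proof. Step 1. Uniqueness.* Test the equation for a difference $\Psi$ of solutions with $\eta^2\Psi$. Here $\eta$ cuts off $(0,\sigma_0)$ and $\sigma=-\infty$, and has arbitrarily small energy. Since $\langle N\tau,\tau\rangle\ge0$, we get $\Psi=0$.

*Step 2. Approximate problem.* Exhaust $D$ by bounded simply connected domains $D_\epsilon$, each bounded by $\bar\Sigma$ and a smooth arc $\Gamma^\epsilon$. We require that $\Gamma^\epsilon$ be vertical near $z_A$, contain $\{0\}\times[\sigma_0-1,0]$, and have an inner normal with nonnegative $\sigma$-component.

Replace $K$ by $K+\epsilon$. Replace $J$ by a smooth cutoff $J_\epsilon\uparrow J$ that vanishes for $t<\epsilon$, and call the resulting operator $N_\epsilon$. Replace the data on $\theta=0$ by a smooth nondecreasing function of $\sigma$, equal to $0$ below $\sigma_0$ and to $m$ above $\sigma_0+\epsilon$.

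The condition on $\Sigma$ is now a Robin condition $\Psi_\sigma+c_\epsilon\Psi=J_\epsilon*\tau$. Its right side is smooth and vanishes near $z_A$. The Lax–Milgram theorem gives a solution, and truncation gives $0\le\Psi\le m$. We need three facts.

1. *$\Psi$ is smooth on $\bar D_\epsilon\setminus\{z_O\}$, and $\tau'(-\alpha)>0$.* Near $z_A$, reflect oddly across $\theta=-\alpha$. Then apply Hopf's lemma to the even reflection of $e^{c_\epsilon\sigma}\Psi$ across $\Sigma$.
2. *$Q\le0$ on $\Gamma^\epsilon\setminus\{z_O\}$.* This follows from $\Psi\ge0$ and from the choice of the arc and the data.
3. *$P\to+\infty$ at $z_O$.* The odd reflection of $m-\Psi$ across $\theta=0$ has piecewise Hölder Neumann data. They jump at $z_O$, because $N_\epsilon\tau(0)\ge\kappa m$. Hence $P=c\log(1/\mathrm{dist})+O(1)$ with $c>0$.

*Step 3. Monotonicity.* We have
$$P_\sigma=-Q_\theta,\qquad Q_\sigma=(K+\epsilon)P_\theta .$$
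So $P$ obeys the maximum principle, and it is strictly monotone along regular level curves of $Q$. Let $\delta>0$ be a regular value of both $Q$ and $Q|_\Sigma$, and let $\mathcal C$ be a component of $\{Q>\delta\}$ in $D_\epsilon\cup\Sigma$. By facts 2 and 3,
$$\inf_{\mathcal C}P\ \text{ is attained on }\bar{\mathcal C}\cap\Sigma. \tag{3.5}$$

Suppose that $\tau'<0$ somewhere, and let $\theta'=\inf\{\tau'<0\}$. Fact 1 gives $\theta'>-\alpha$, and (3.1) gives $Q(\theta',0)\ge\kappa\tau(\theta')>0$. Choose $\delta<Q(\theta',0)$, and let $\mathcal C$ be the component containing $(\theta',0)$. Put $\theta''=\sup\{\theta:(\theta,0)\in\mathcal C\}$.

The minimum $P_*<0$ of $\tau'$ on $[-\alpha,\theta'']$ is attained at some $\theta_*\in(\theta',\theta'']$ with $\theta_*<0$. By (3.5), $P\ge P_*$ on $\bar{\mathcal C}$. Since $N_\epsilon$ only involves values to the left,
$$Q_\theta(\theta_*,0)=N_\epsilon\tau'(\theta_*)\le\kappa P_*<0,\qquad\text{so}\qquad P_\sigma(\theta_*,0)>0.$$

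If $\theta_*<\theta''$, join $(\theta',0)$ by an arc in $\mathcal C$ to a point of $\Sigma$ to the right of $\theta_*$. This arc and $\Sigma$ enclose a subdomain of $D_\epsilon$ with $P\ge P_*$ on its boundary. But $P<P_*$ just below $(\theta_*,0)$, which contradicts the maximum principle.

If $\theta_*=\theta''$, the curve $Q=\delta$ enters $D_\epsilon$ from $(\theta_*,0)$ in the direction $(-Q_\sigma,Q_\theta)$ and lies in $\bar{\mathcal C}$. The derivative of $P$ in that direction is $-(K+\epsilon)P_\theta^2-P_\sigma^2<0$. This contradicts $P\ge P_*$.

Hence $\tau'\ge0$. By (3.5), $P\ge0$ wherever $Q>0$.

*Step 4. Bounds and limit.* Now $Q\ge0$ on $\Sigma$, so $\Psi$ is a subsolution for the Neumann condition. This gives the first bound in (3.4). For the second, use the barrier $v=q^2\cos3(\theta+\alpha/2)$. It satisfies $\mathcal Lv=(11M^2-5)v/\rho^2<0$ at low speeds.

By (3.1), $\int_\Sigma Q\le Cm$. Testing with $\eta^2\Psi$, and with $\eta^2(\Psi-m)$ near the part of the boundary where $\Psi=m$, gives local energy bounds independent of $\epsilon$. A weak limit as $\epsilon\to0$ solves (3.3) and inherits all the inequalities. The same compactness argument, together with uniqueness, gives continuous dependence. ∎

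The next lemma applies to these solutions and to their limits.

**Lemma 3.3.** *Let $\mathcal U$ be a union of rectangles $(\theta',0)\times(-\delta(\theta'),0)$ with $\theta'\downarrow-\alpha$. Let $0\le\Psi\le m$ have finite energy in each rectangle and solve (2.2) weakly, with $\Psi=m>0$ on $\theta=0$ and $Q=N\tau$ on $\Sigma$. Assume that $\tau$ is nondecreasing, that $\tau(-\alpha+)=0$, and that $P\ge0$ wherever $Q>0$.*

*Then $\Psi$ is smooth up to $\Sigma$ and continuous at $z_O$, and $P,Q>0$ on $\Sigma$. At each point of $\Sigma\cup\{z_O\}$, the modulus of continuity of $\Psi$ is controlled by that of $\tau$.*

*Proof. Step 1. Smoothness.* Cut off $J$ beyond $t=\alpha$ and adjust $\kappa$. Then $N$ is unchanged on $\Sigma$ and is a pseudodifferential operator of order $2/3$.

Let $v=\eta(\theta)\beta(\sigma)\Psi$, with cutoffs near a point of $\Sigma$. Up to smooth terms,
$$\mathcal Lv=\partial_\theta(2K\eta'\beta\Psi)-K\eta''\beta\Psi,\qquad (v_\sigma+Nv)|_{\sigma=0}=[N,\eta]\tau .$$
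The commutator has order $-1/3$. Take the Fourier transform in $\theta$ and multiply by $\bar{\hat v}$. The term containing $N$ has nonnegative real part, and the energy controls $|\xi|^{2/3}|\hat v(\xi,0)|^2$. So if $d$ tangential derivatives of $\Psi$ have locally finite energy, then so do $d+1$. Normal derivatives are obtained from (2.2).

*Step 2. Positivity.* If $\tau$ vanished at a point of $\Sigma$, the Cauchy data would vanish to its left. Holmgren's theorem would give $\Psi\equiv0$, which is false. So $Q\ge\kappa\tau>0$ on $\Sigma$, and hence $P\ge0$ near $\Sigma$.

If $\tau'(\theta)=0$, then $P_\sigma(\theta,0)\le0$, and therefore
$$0\le N\tau'(\theta)=-\int_0^\infty\tau'(\theta-t)J(t)\,dt .$$
So $\tau'$ vanishes on an interval of fixed length to the left of $\theta$. Repeating this gives $\tau(\theta)=0$, a contradiction.

*Step 3. The corner $z_O$.* Let $c=m-\tau(0-)$. By (3.1) and dominated convergence against the measure $\tau'\,d\theta$, we have $\int_{-\delta}^0N\tau=o(\delta^{1/3})$.

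So a subsequence of $m-\Psi(\delta\theta,\delta^{2/3}\sigma)$ converges, as $\delta\to0$, to a bounded solution of $-(\gamma+1)\sigma v_{\theta\theta}+v_{\sigma\sigma}=0$ in the quadrant. The limit vanishes on $\theta=0$ and has weak Cauchy data $(c,0)$ on $\sigma=0$. Holmgren's theorem gives $v\equiv c$, so $c=0$.

Finally, $(\theta-\theta')^2-\sigma-C\sigma^2$ is a local barrier at $(\theta',0)$ for the Dirichlet problem. This proves the continuity statements. ∎

### 3.3. Supersonic continuation

**Theorem 3.4.** *Let $\tau\in C[-\alpha,0]\cap C^\infty(-\alpha,0)$ satisfy $\tau(-\alpha)=0$, $\tau(0)=m$ and $\tau'>0$. Put $w=w[\tau]$ and $b=m+w(0)$. Then the curve*
$$X(\theta,0)=A+w'\mathbf t-(w+\tau)\mathbf n \tag{3.6}$$
*is a graph $x=x_s(y)$, $0\le y\le b$, joining $A$ to a point $O$ of the axis. Except for $A$, it lies strictly below the line $\Pi$ through $A$ of slope $-\tan\alpha$.*

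*The Cauchy data $(\tau,-N\tau)$ generate a flow in a region $x_s(y)\le x\le x_e(y)$, $0\le y<b$, with $x_s<x_e$. This flow is supersonic off the curve (3.6) and has properties (ii) and (iii) of Theorem 4.1 in that region.*

*Proof.* On (3.6) we have $y_\theta=Q\sin\theta-P\cos\theta<0$, so the curve is a graph.

*Step 1. First sheet.* Put $\Psi=h_\sigma*\tau$ on
$$T_1=\{-\alpha\le s\le0,\ s\le r\le r_1\}.$$
Here $\nu\le\nu_1$, so the gas is the true one. The function $\Psi$ is continuous.

The Cauchy problem for (2.2) with data on $\sigma=0$ is well posed in $C^\infty$, with characteristic domains of dependence [12]. So $\Psi$ is smooth in $\{-\alpha<s\le r<0\}$. Every line $r=\mathrm{const}$ reaches the region $s<-\alpha$, where $\Psi=0$, and every line $s=\mathrm{const}\in(-\alpha,0)$ reaches this triangle. By propagation of singularities, $\Psi$ is smooth for $-\alpha<s<0$.

In that region $P=h_\sigma*\tau'>0$. By Lemma 3.1(a),
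$$U=\frac\Psi{\bar\sigma-\sigma}+\int\big(\Psi(\theta,\sigma)-\Psi(\theta-t,\sigma)\big)\,\omega_\sigma(dt)>0,\qquad V=U+2kP>0 .$$
For $\sigma>0$, the function $U$ is continuous up to $s=-\alpha$ and up to $s=0$. Integrating (2.6), with $V\in L^1(ds)$, shows that $U(r,0)$ is smooth for $r>0$.

Define $X$ by (2.3) and (3.6). We have $|X_r|\le C|\Psi_r|$ and $|X_s|\le C|\Psi_s|$, and $\Psi$ is monotone in each of $r$ and $s$. Hence $X$ is continuous on $T_1$, and $X=A$ on $s=-\alpha$.

Each point of (3.6) is reached from $A$ along a line $r=\mathrm{const}\le0$. The image of that line has inclination $\theta-\mu$, which is less than $-\alpha$ by (2.7). This proves the statement about $\Pi$.

*Step 2. Second sheet.* On $T_2=\{-r\le s\le0,\ r\le r_1\}$ we solve (2.6) for the true gas, with $U(r,0)$ from Step 1 and $U+V=0$ on $\theta=0$. For $u=U/a$ and $v=-V/a$, this reads
$$u(r,s)=u(r,0)+\int_s^0\lambda v\,ds',\qquad v(r,s)=u(-s,s)+\int_{-s}^r\lambda u\,dr'. \tag{3.7}$$
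Cut off the data for $r<\epsilon$. Then (3.7) is a Volterra system with bounded positive kernels, and its solutions increase as $\epsilon\downarrow0$.

By (2.5), their stream functions vanish on $\theta=0$, and
$$\int_{-r}^0\frac{|V|}{2k}\,ds=\psi(r,0)\le m-\Psi(r,0).$$
So $u$ is bounded uniformly in $\epsilon$ for $r$ bounded away from $0$, and $v$ is bounded uniformly for $s$ bounded away from $0$.

The limit solves (3.7), has $U>0>V$, and is smooth for $s<0$ by iteration. Its stream function is continuous, matches that of $T_1$ on $s=0$, and tends to $0$ at the origin. Extend $X$ from $s=0$ by (2.5). Then $X$ is continuous on $T_2$ and maps $\theta=0$ monotonically into the axis. Odd reflection of $\psi$ across $\theta=0$ is smooth.

*Step 3. Injectivity.* Glue $T_1$ to $T_2$ along $s=0$. For $-\alpha<r\le r_1$, the image of the line $r=\mathrm{const}$ runs from $A$ to the sonic curve or to the axis. Its direction angle is $\theta-\mu\in(-\pi,0)$ on both sheets. So it is a graph $x=\Xi(r,y)$.

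Since $U>0$, (2.5) gives $\Xi_r>0$ off the image of $s=0$. That image has direction angle $\theta+\mu\in(0,\pi)$, so it meets each horizontal line at most once. Hence $\Xi$ is strictly increasing in $r$. Away from $s=-\alpha$, the map $X$ is therefore a homeomorphism onto the stated region, with $x_e=\Xi(r_1,\cdot)$.

The velocity is thus continuous, and it is smooth off the image of $s=0$. Near that curve, $U$ and $|V|$ are locally bounded below except at $O$, which gives the Lipschitz bound. Finally, $\sigma_\varphi=P/(UV)>0$ on both sheets, and $Q>0$ on $\Sigma$ means that the sonic curve is not orthogonal to the flow. ∎

## 4. Solvability of nonlinear problem and main results

Given the sonic curve $x=x_s(y)$, let $\Omega$ denote the part of the upper half nozzle upstream of it.

**Theorem 4.1 (Existence).** *Let $f$ satisfy (C) with $\alpha<\alpha_*$. Then there are a number $m\in(0,b)$, two curves $x=x_s(y)$ and $x=x_e(y)$ from $A$ to the axis with $x_s<x_e$ on $[0,b)$, and a flow with flux $m$ in the whole part of the nozzle upstream of $x=x_e(y)$, with the following properties.*

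1. *(i) In $\Omega$ the flow is analytic and subsonic, with positive horizontal velocity. It is sonic on $x=x_s(y)$ and supersonic for $x_s<x\le x_e$.*
2. *(ii) Inside the nozzle the velocity is continuous. It is locally Lipschitz away from $O=(x_s(0),0)$, and $C^\infty$ off the Mach line that leaves $O$ downstream.*
3. *(iii) For $0<y<b$ the sonic curve is smooth and nowhere orthogonal to the flow. The acceleration is positive on it and at all smooth supersonic points. The Mach lines $r=\mathrm{const}$, the last of which is $x=x_e(y)$, form a fan centred at $A$.*

The flow does not depend on the divergent part of the nozzle.

For uniqueness, call a flow *admissible* if it satisfies the following two conditions.

- **(A1)** It is smooth and subsonic in the region $\Omega$ upstream of some curve from $A$ to the axis, and $0\le\psi\le m$ there. The velocity is continuous on $\bar\Omega$, is sonic exactly on that curve, and has a nonzero subsonic limit as $x\to-\infty$.
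- **(A2)** It is smooth across the open sonic curve. The map $(\theta,\sigma)$ takes that curve and an adjoining supersonic region diffeomorphically onto $\{-\alpha<s\le r<0\}$, and its inverse tends to $A$ as $s\to-\alpha$.

**Theorem 4.2 (Uniqueness).** *Assume in addition that $f\in C^{1,1}(-\infty,0]$ is constant for $x\le x_0$, strictly concave on $[x_0,x_1]$, and linear on $[x_1,0]$, where $x_0<x_1<0$. Then the flow of Theorem 4.1 is admissible. Every admissible flow has the same mass flux and the same sonic curve, and coincides with it in the regions of (A1) and (A2).*

**Theorem 4.3 (Global flows).** *There is $\alpha_1(\gamma)>0$ such that, if $\alpha<\alpha_1$, every wall satisfying (C) has a nondecreasing continuation in $C^1[0,\infty)$ for which the flow of Theorem 4.1 extends to the entire nozzle. The extension is locally Lipschitz and supersonic. For large $x$ it is exactly uniform, with Mach number $M_*$.*

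### Proof of Theorem 4.1

*Step 1. Slit solutions are flows in polygons.* Let $\Psi$ solve (3.3). Put
$$w=w[\tau],\qquad B=m+w(0),\qquad W=w+\int_0^\sigma\frac{K\Psi}q\,d\sigma' .$$
The last identity in (2.4) holds on $\Sigma$, and its two sides have the same $\sigma$-derivative. So it holds in $D$. Define $X$ by (2.4), with $A=(0,B)$. By (3.2), $m<B\le Cm$.

In a slit-free rectangle along $\Sigma$, rescaled interior estimates give $|P|\le Cm|\sigma|^{-3/2}$. By reflection this holds up to $\theta=0$ and $\theta=-\alpha$. Hence
$$W_\theta=w'+O(m|\sigma|^{1/2}). \tag{4.1}$$
With (3.4) and Lemma 3.3, this shows that $X$ is continuous up to $\bar\Sigma$. It maps $\bar\Sigma$ onto the graph (3.6).

On the vertical sides of $D$ we have $Q=0$, and $P$ has a strict sign by Hopf's lemma. So (2.3) and (2.4) give the rest of the boundary correspondence.

- The segment $\{0\}\times(\sigma_0,0)$ is mapped monotonically into the axis, and $\Gamma_0$ into the line $y=H:=m/j(\sigma_0)$.
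- Near $(0,\sigma_0)$, $\Psi$ is a multiple of a polar angle plus a function with gradient $o(1/\mathrm{dist})$. So $x\to-\infty$ there, while $y$ stays bounded.
- At the other slit tips $|\nabla\Psi|=O(\mathrm{dist}^{-1/2})$, so $X$ is continuous there.
- For $1\le i<n$, the two sides of $\Gamma_i$ are mapped monotonically onto a segment of direction $\mathbf t(\theta_i)$. Its length is $\ell_i=\int(K/q)[P]\,d\sigma$, where $[P]>0$ is the jump of $P$. The side $\theta=-\alpha$ gives a last segment of length $\ell_n$, ending at $A$.
- By (3.4), each end $\sigma=-\infty$ is mapped to a single point, a vertex.

The wall is therefore a convex polygon, and $H-B=\sum\ell_i|\sin\theta_i|$. Its support function relative to $A$ is $g=-W(\cdot,-\infty)$, that is,
$$g(\theta)=\int_{-\infty}^0\frac{K\Psi}q\,d\sigma-w(\theta)=\sum_{\theta_i<\theta}\ell_i\sin(\theta-\theta_i). \tag{4.2}$$

The map $X$ is locally quasiregular in $D$, and it takes the prime-end boundary homeomorphically onto a Jordan curve on the sphere. Since $y$ is bounded, its degree is $0$ outside that curve and $1$ inside. So $X$ is injective. It follows that $\nabla\Psi\ne0$, and $X$ is a diffeomorphism onto the subsonic region of the polygonal nozzle.

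*Step 2. Every convex polygon occurs.* Fix the angles and target lengths $\ell_i^*>0$, and take $m=1$. By (4.2) and Theorem 3.2, $\ell_i$ and $B$ are continuous functions of $(\sigma_i)$.

Since $w\ge0$, (4.2) and (3.4) give
$$g(\theta_i)\le m\,\frac{\theta_i+\alpha}\alpha\Big(\frac1{j(\sigma_i)}-1\Big),\qquad 0\le i<n. \tag{4.3}$$
For $1\le i<n$ and $\sigma_i\le-1$, test $\mathcal L\Psi=K[P]\,\delta(\theta-\theta_i)$ against $1/q$ times a cutoff of $\Gamma_i$. By (3.4),
$$\ell_i\le C\,q(\sigma_i)/q(\sigma_0)^2, \tag{4.4}$$
where $C$ depends on the angles.

Put $d_i=\sum_{i'>i}(\ell_{i'}-\ell_{i'}^*B/b)$. Define $F_0=d_0$ and $F_i=d_i-\beta(\sigma_i)d_{i-1}$ for $1\le i<n$. Here $\beta$ is continuous, equals $1$ for $\sigma\le-2$, and equals $0$ for $\sigma\ge-1$.

By (4.3), $F_i<0$ when $\sigma_i$ is near $0$. When $\sigma_0$ is very negative, $H-B$ is large, so $F_0>0$. Once the range of $\sigma_0$ is fixed, (4.4) gives $F_i=\ell_i^*B/b-\ell_i>0$ for very negative $\sigma_i$.

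Thus each $F_i$ has opposite signs on the two corresponding faces of a box. By the Poincaré–Miranda theorem, the $F_i$ have a common zero. There all $d_i$ vanish, so $\ell_i=\ell_i^*B/b$. Multiplying $\Psi$ by $b/B$ gives the target polygon.

*Step 3. Limit near the sonic line.* Approximate $f$ locally uniformly by polygons $f^l$. Take $f^l$ to be the minimum of finitely many support lines, including $\Pi$, and of a horizontal line whose height tends to $f(-\infty)$. Let $\Psi^l$, $X^l$, $g^l$, $\Omega^l$ be the objects of Steps 1 and 2. Along a subsequence, $m^l\to m\in[b/C,b]$.

Each $g^l$ is nondecreasing. Since $f'(0-)=-\tan\alpha$, we have $\liminf g^l(\theta')>0$ for every $\theta'>-\alpha$. By (4.3), a fixed rectangle $(\theta',0]\times(-\delta(\theta'),0)$ therefore meets no slit for large $l$.

The energy bounds of Theorem 3.2 and Helly's theorem give a limit $\Psi$ that satisfies the hypotheses of Lemma 3.3. So $\tau$ is continuous, smooth in the interior, and has $\tau'>0$. By monotonicity $\tau^l\to\tau$ uniformly, and hence $w^l\to w$ in $C^1$. In particular $b=m+w(0)>m$.

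The sonic curves converge uniformly to (3.6). By Lemma 3.3 and (4.1), $X^l$ converges uniformly to a continuous map $X$ near each point of $\Sigma\cup\{z_O\}$. Theorem 3.4 supplies the supersonic flow. It lies in $y<b$, and hence inside the nozzle.

*Step 4. Limit in the subsonic region.* Every compact subset of $\Omega$ lies in $\Omega^l$ for large $l$. Suppose that $X^l(z^l)\to X_0$ and $z^l\to(\theta',0)$.

If $\theta'>-\alpha$, then $X_0$ lies on the sonic curve by Step 3. If $\theta'=-\alpha$, then (3.4) gives
$$(X^l(z^l)-A)\cdot\mathbf n=-(W^l+\Psi^l/j)(z^l)\to0,$$
so $X_0\in\Pi$. But $\Omega$ and its open boundary on the axis lie strictly below $\Pi$, by Theorem 3.4.

Hence the approximating flows are uniformly subsonic on compact subsets of the symmetrized domain. By elliptic estimates, the stream functions $\psi^l$ converge there to an analytic subsonic solution $\psi$. We have $\psi_y\ge0$, so $\psi_y>0$ by the strong maximum principle.

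Finally, $|\nabla\psi^l|\le1$. Integrate along vertical segments to the wall and along horizontal segments to the sonic curve. This shows that $\psi$ is continuous on $\bar\Omega$, equals $m$ on the wall, and equals $m-\tau$ on the sonic curve.

*Step 5. Matching.* The subsonic and supersonic parts of $\Psi$ have the same Cauchy data, so $\Psi$ is smooth across $\Sigma$. There the Jacobian of $X$ equals $Q^2>0$. Since $X^l\to X$, the limit flow is given by $X^{-1}$ near the open sonic curve, and it is smooth across that curve.

It remains to prove continuity at $O$ from within $\Omega$. Let $R\subset\mathcal S$ be a small square with corner $z_O$. The images under $X^l$ of its two inner sides cut $X^l(R)$ off from the rest of $\Omega^l$. They converge uniformly to a curve that misses $O$. Indeed, $y>0$ at interior points because $X$ is open, $y>0$ at the end on $\Sigma$, and $x<x_s(0)$ at the end on $\theta=0$ by Hopf's lemma.

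A point of $\Omega$ close to $O$ is joined to the sonic curve by a short horizontal segment. So it lies in $X^l(R)$ for large $l$, and its velocity lies in $\bar R$. ∎

### Proof of Theorem 4.2

*Step 1. The constructed flow is admissible.* Now $g^l(\theta)\ge|x_1|\sin(\theta+\alpha)$, so (4.3) keeps all slit tips below a fixed level. Then $X^l$ converges uniformly up to $z_A$ as well.

The arguments of Steps 4 and 5 above show that the flow is uniformly subsonic in $\Omega$ outside any neighbourhood of the sonic curve, and that its velocity is continuous at $A$ from within $\Omega$. Elliptic boundary estimates give continuity up to the wall. Far upstream, $\psi_x$ is a bounded solution of a uniformly elliptic equation and vanishes on both sides of the strip. So it decays, and the velocity has a limit. Condition (A2) follows from Theorem 3.4.

*Step 2. The hodograph of an admissible flow.* By Hopf's lemma and the maximum principle for derivatives of $\psi$, we have $q>0$ on $\bar\Omega$ and $-\alpha<\theta<0$ in $\Omega$.

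The strictly concave part of the wall is mapped onto a continuous graph $\sigma=S(\theta)<0$, $-\alpha\le\theta\le0$. The sonic curve is mapped onto $\bar\Sigma$, and the rest of the boundary into the lines $\theta=0$ and $\theta=-\alpha$. By the argument principle, $\Omega$ is mapped diffeomorphically onto $\{S(\theta)<\sigma<0\}\subset\mathcal S$, with monotone boundary correspondence.

Extend $\Psi$ by zero below the graph. It is continuous on $\bar{\mathcal S}$ except at $(0,\sigma_\infty)$, where $j(\sigma_\infty)=m/f(-\infty)$. On $\theta=0$ it equals $m$ above this point and $0$ below it.

By (A2), $\Psi=0$ on $s=-\alpha$. For $\sigma'>0$, the Darboux problem with data on $s=-\alpha$ and on $\sigma=\sigma'$ has a unique solution. Hence $\Psi_\sigma=-G(\sigma',\partial_\theta)\Psi$ on $\sigma=\sigma'$. Letting $\sigma'\to0$ gives $Q=N\tau$ on $\Sigma$.

By (2.4), $W=w[\tau]$ on $\Sigma$, and $W=-g$ on the graph, where $g$ is the support function of the wall. Therefore
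$$\int_{-\infty}^0\frac{K\Psi}q\,d\sigma=g+w[\tau],\qquad b=m+w[\tau](0). \tag{4.5}$$

For a function $\Phi$ that vanishes at low speeds, $(1/q)_{\sigma\sigma}=K/q$ gives
$$(\partial_\theta^2+1)\int_{-\infty}^0\frac{K\Phi}q\,d\sigma=\int_{-\infty}^0\frac{\mathcal L\Phi}q\,d\sigma-(\Phi_\sigma+\Phi)\big|_\Sigma \tag{4.6}$$
in the sense of distributions. The distribution $\mathcal L\Psi$ is a nonnegative measure on the graph. By (4.5) and (4.6), *the projection of $q^{-1}\mathcal L\Psi$ to the $\theta$-axis is $g''+g$.* It is the same for all admissible flows.

*Step 3. A comparison principle.* Take two admissible flows, indexed by $1$ and $2$. Let $\mathcal G$ be a union of components of $\{\Psi_1>\Psi_2\}$ in $\mathcal S\cup\Sigma$. Put $\Phi=(\Psi_1-\Psi_2)1_{\mathcal G}$ and $\phi=\Phi|_\Sigma$. Assume:

- (a) $\Phi\to0$ as $\theta\to0$, for almost every $\sigma$;
- (b) if $(\theta,0)\in\mathcal G$, then $\mathcal G$ contains every $(\theta',0)$ with $\theta'<\theta$ and $\tau_1(\theta')>\tau_2(\theta')$.

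We claim that $\mathcal G$ is empty.

Let $I$ be the open set of those $\theta$ for which $S_1(\theta)<S_2(\theta)$ and the segment $\{\theta\}\times(S_1,S_2]$ lies in $\mathcal G$. Let $R_i$ be the restriction of $\mathcal L\Psi_i$ to $\theta\in I$.

In $\mathcal G$ we have $\mathcal L\Phi=-R_2$, and elsewhere $\Phi$ takes its minimum value $0$. So $\mathcal L\Phi+R_2$ is a nonnegative measure (Kato's inequality). On $\{\theta\in I,\ \sigma<S_2\}$ we have $\Phi=\Psi_1$, so this measure equals $R_1$ there. Hence $\mathcal L\Phi\ge R_1-R_2$. By Step 2, the projection of $q^{-1}\mathcal L\Phi$ is nonnegative.

Next, $-\Phi_\sigma\ge N\phi$ on $\Sigma$. At points of $\mathcal G$ this follows from (3.1) and (b). At the other points, $-\Phi_\sigma\ge0\ge N\phi$.

Put $Z=\int(K\Phi/q)\,d\sigma$ and $Y=Z-w[\phi]$. Then (4.6) gives $Y''+Y\ge0$. Since $Y(-\alpha)=0$, the ratio $Y/\sin(\theta+\alpha)$ is nondecreasing. Its limit at $-\alpha$ is nonnegative, because $Z\ge0$ and $w[\phi]=o(\theta+\alpha)$.

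By (a), $Y(0)=-w[\phi](0)\le0$. So $Y\equiv0$ and $w[\phi](0)=0$. Now (3.2) gives $\phi=0$, and then $Z=0$. This proves the claim. It also holds with the indices exchanged.

*Step 4. Conclusion.* Suppose that $m_1>m_2$. On $\theta=0$, the difference $\Psi_1-\Psi_2$ is positive above $\sigma_{\infty,1}$, negative between $\sigma_{\infty,2}$ and $\sigma_{\infty,1}$, and zero below $\sigma_{\infty,2}$. By (4.5) and (3.2), $\tau_1<\tau_2$ somewhere.

Let $\mathcal G_-$ be the component of $\{\Psi_1<\Psi_2\}$ adjoining the middle segment. It meets $\Sigma$. Otherwise Step 3 would apply to the union of the remaining components, and would give $\tau_1\ge\tau_2$.

So an arc in $\mathcal G_-$ joins the middle segment to $\Sigma$. The components of $\{\Psi_1>\Psi_2\}$ on the side of this arc containing $\theta=-\alpha$ satisfy (a) and (b). By Step 3, $\Psi_1\le\Psi_2$ for $\theta$ near $-\alpha$.

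Above both graphs, $\Psi_1-\Psi_2$ is analytic and not identically zero. Hopf's lemma on the side $\theta=-\alpha$ therefore gives
$$\int\frac Kq(\Psi_1-\Psi_2)\,d\sigma\le-c(\theta+\alpha),\qquad c>0,$$
for $\theta$ near $-\alpha$. By (4.5), the left side equals $w[\tau_1-\tau_2]=o(\theta+\alpha)$. This is a contradiction.

Hence $m_1=m_2$. Step 3, applied to all components of either sign, now gives $\Psi_1=\Psi_2$ in $\mathcal S$. The Cauchy data on $\Sigma$ then agree, and (2.4) shows that the flows coincide. ∎

### Proof of Theorem 4.3

Let $\alpha\le\nu_*/2$, so that $r_1=\nu_*$ and the kernels $h_\sigma$ do not depend on $\alpha$. On the part of the line $r=r_1$ in $T_1$ we have $\nu_*/2\le\nu\le3\nu_*/4$. So $\lambda$ is bounded there, and Lemma 3.1(c) gives, for small $\alpha$,
$$P=h_\sigma*\tau'\ge c\,\alpha^{-5/6}\tau(s)\ge c\,\alpha^{-5/6}\Psi\ge2\lambda\Psi. \tag{4.7}$$

We attach a simple wave, as in the classical design of wind tunnels [7]. Let $(\varphi_e,\psi_e)$ run along the Mach line $r=r_1$ from $A$ to the axis. Along it, $s$ first increases from $-\alpha$ to $0$ and then decreases to $-r_1$. Assign the state $(r_1,s)$ to the segment
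$$\varphi=\varphi_e+k(\psi-\psi_e),\qquad \psi_e\le\psi\le m .$$
At fixed $\psi$, (2.5) gives
$$\partial_s\varphi=V-2\lambda k(\psi-\psi_e).$$
On the first part this is at least $2k(P-\lambda\Psi)$, which is positive by (4.7). On the second part it is negative, because $V<0$. In both cases $\varphi$ increases along the family, so the segments do not cross.

Beyond the last segment, take the uniform state $\theta=0$, $\nu=\nu_*$. This defines a locally Lipschitz solution in the rest of the strip $0\le\psi\le m$.

Integrate $dX=\mathbf t\,d\varphi/q+\mathbf n\,d\psi/j$. The line $\psi=m$ becomes a $C^1$ graph issuing from $A$, of inclination $(r_1+s)/2\ge0$, which is eventually horizontal. We take it as the divergent wall. The map $X$ preserves orientation, is injective on the boundary, and is affine far downstream. So it is a homeomorphism onto the remaining part of the nozzle. ∎

**Remark 4.4.** In Theorem 4.3 we have $\theta<0$ in $\Omega$, $\theta_\varphi>0$ on the first sheet, and $\theta\ge0$ further downstream. So each streamline $0<\psi<m$ has a single throat, where it is smooth with positive curvature. Streamlines near the wall thus bound de Laval nozzles with rounded throats that carry global shock-free flows and lie, locally uniformly, as close as we like to the sharp-throated nozzle.

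**Remark 4.5.** We do not know whether the bound $\alpha<\alpha_*$ is necessary. At the single point $O$ we have proved only that the velocity is continuous. Uniqueness is proved among admissible flows, for the walls of Theorem 4.2. We make no claim beyond the Mach line $x=x_e(y)$ for a divergent wall prescribed in advance, nor for a prescribed rounded throat.
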